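\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\def\a{\alpha}
\def\l{\lambda}
\def\e{\varepsilon}
\def\g{\gamma}
\def\om{\omega}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\N{\mathbb N}
\def\bA{\mathbb A}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cW{\mathcal W}

\title[Aubry-Mather sets in Birkhoff attractors]{Aubry-Mather Sets and Strange Birkhoff Attractors for Weakly Dissipative Systems in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

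\begin{abstract}
We extend the theory of Birkhoff and Le Calvez on weakly dissipative twist maps to conformally symplectic Tonelli systems on any closed manifold of dimension $n$. When the conservative limit has a region of instability in Mather's sense, every rotation vector of this region is realized in the Birkhoff attractor by a measure on an Aubry-Mather set, which is a Lipschitz graph made of locally minimizing orbits. When the instability comes from either Mather's or Arnold's mechanism and involves two rotation vectors, the attractor has entropy at least $\delta$ and Hausdorff dimension at least $n+\delta$, with $\delta>0$ independent of the dissipation. As an application, along a resonance of a nearly integrable system, Arnold diffusion generically produces a strange attractor whose rotation set does not shrink with the perturbation.
\end{abstract}

\maketitle

\section{Introduction}

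A dissipative twist map of the annulus can carry Aubry-Mather sets of a whole interval of rotation numbers inside a single attractor. In this article we prove the corresponding statement, for weak dissipation, in any number of degrees of freedom, and we describe the complexity of the attractor that contains these sets.

The two-dimensional picture goes back to Birkhoff \cite{Bir}. He associated to a dissipative twist map an invariant continuum with an upper and a lower rotation number. He found that these numbers differ when a weak friction is added to a conservative map with a zone of instability (see also \cite{LC2}). Le Calvez \cite{LC1} proved that every intermediate number is the rotation number of an Aubry-Mather set in the attractor, and Casdagli \cite{Cas} studied the periodic case. When the two numbers differ, the attractor is indecomposable \cite{Cha} and has positive entropy \cite{PPS}. All these arguments use the topology of the plane.

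In higher dimension the natural class is that of {\it conformally symplectic} systems. Invariant Lagrangian graphs are by now well studied there; see \cite{CCD} for KAM theory, \cite{ASZ} for integrability and \cite{KMW,ZZ} for persistence and breakdown in twist maps. For the regime in which no such graph exists, Mar\`o and Sorrentino \cite{MS} constructed an Aubry set and a Mather set from the discounted Hamilton-Jacobi equation. Their construction gives {\it one} Aubry set for each system, whereas Le Calvez's theorem gives a family with prescribed rotation numbers. Later, Arnaud, Humili\`ere and Viterbo \cite{AHV} defined a Birkhoff attractor in every dimension. They showed that it has Hausdorff dimension at least $n$ and, for autonomous Tonelli systems, that it contains the Aubry set of \cite{MS}. They also observed that any flow can occur on a smooth Birkhoff attractor, so that its rotation set alone cannot force a complicated shape. To our knowledge, no general result provides Aubry-Mather sets with prescribed rotation vectors in these attractors, or a criterion for their dimension to exceed $n$.

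We obtain both from the instability of the conservative limit. Friction multiplies the cohomology class of a Lagrangian graph by a factor $b<1$ at each period. To keep a class $c$ stationary one has to add a drift of class $(1-b)c$, which in general changes the system. However, if the drift is a closed form that vanishes near the minimizing orbits, then these orbits solve the original equations too. The same device allows one to move from one class to another.

Closed forms vanishing near minimizing orbits were introduced by Mather \cite{Mat93} to construct connecting orbits of conservative systems. We use his mechanism, and the variational form of Arnold's mechanism \cite{CY}, in the language of Bernard's pseudographs \cite{Ber}. Our contribution is to use them to balance friction for all time, with an exact rotation vector, and within the Birkhoff attractor. Diffusion over a finite range of energies in a dissipative model was proved by geometric methods in \cite{AGS}.

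\subsection{Setting and statement of the main results}

Let $M$ be a closed connected Riemannian manifold of dimension $n$, with projection $\pi:T^*M\to M$. For $\l\in[0,1]$, let $H_\l(t,x,p)$ be a $C^2$ function on $[0,1]\times T^*M$, depending continuously on $\l$ in the $C^2_{\rm loc}$ topology. We assume that it is {\it Tonelli}: $\partial_p^2H_\l$ is positive definite and $H_\l$ is superlinear in $p$, uniformly in $(\l,t,x)$. We also assume that every solution of
\begin{equation}\label{motion}
\dot x=\partial_pH_\l,\qquad \dot p=-\partial_xH_\l-\l p
\end{equation}
extends to $[0,1]$, and we repeat the equation periodically in time. Let $f_\l$ be the time-one map. It multiplies the symplectic form by
$$b:=e^{-\l}.$$
There are two main cases. If $H_\l=H$, we have a time-periodic system with friction. If $H_\l=e^{-\l t}H(t,x,e^{\l t}p)$, then $f_\l$ is the conservative map $f_0$ followed by $(x,p)\mapsto(x,bp)$. A friction directed towards a nonzero cohomology class reduces to \eqref{motion} by a translation in the fibres \cite[Remark 2]{MS}.

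Fix closed forms $\om_c$ of class $c\in H^1(M;\R)$, depending linearly on $c$. For $z\in T^*M$, let $\g_z:[0,1]\to M$ be the projected trajectory of $z$, and define $D_\l(z)\in H_1(M;\R)$ by $\langle c,D_\l(z)\rangle=\int_{\g_z}\om_c$. The {\it rotation vector} of a compactly supported invariant probability measure $\mu$ is $\int D_\l\,d\mu$.

Let $L_\l$ be the Lagrangian of $H_\l$. We set
\begin{gather*}
\bA_\l(\g)=\int_0^1e^{\l(t-1)}L_\l(t,\g,\dot\g)\,dt,\\
A_{\l,c}(x,y)=\min\Big\{\bA_\l(\g)-b\int_\g\om_c:\ \g(0)=x,\ \g(1)=y\Big\},\\
T_{\l,c}u(y)=\min_{x\in M}\big(b\,u(x)+A_{\l,c}(x,y)\big).
\end{gather*}
The {\it pseudograph} of a class $c$ and a semiconcave function $u$ is
$$\cG(c,u)=\{(x,\om_c(x)+du(x)):\ u\text{ is differentiable at }x\}.$$
For $\l>0$, the contraction $T_{\l,0}$ has a unique fixed point $u_\l$. In the autonomous case this is the solution of the discounted Hamilton-Jacobi equation studied in \cite{DFIZ,MS}. We shall work inside the closed invariant set
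$$\cW_\l:=\overline{\bigcup_{k\ge0}f_\l^k\big(\cG(0,u_\l)\big)}.$$

For $\l=0$ we write $A_c=A_{0,c}$ and $T_c=T_{0,c}$. There is a unique number $\a(c)$ such that $u=T_cu+\a(c)$ has solutions, called {\it weak KAM solutions} of class $c$. The function $\a$ is Mather's convex superlinear function, and $\beta$ denotes its conjugate. A {\it chain} is a sequence of points of $M$, and the {\it defect} of a step $x\to y$ with respect to $(c,u)$ is
$$u(x)+A_c(x,y)+\a(c)-u(y)\ge0.$$
Let $\cI(c,u)\subset M$ be the set of points of bi-infinite chains with zero defects. The part $\widetilde\cI(c,u)$ of $\cG(c,u)$ above it is a compact invariant Lipschitz graph. The union and the intersection of these graphs, over all solutions $u$, are the Ma\~n\'e set $\widetilde\cN_c$ and the Aubry set $\widetilde\cA_c$. The latter splits into static classes (see Section \ref{sec:action}).

Call a compact set {\it acyclic} if all the forms $\om_c$ are exact on a neighbourhood of it. We consider two types of classes $c$.
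\begin{itemize}
\item[(M)] $\cI(c,u)$ is acyclic for every weak KAM solution $u$ of class $c$.
\item[(A)] For the lift of the system to some finite connected cover of $M$, the number of static classes is finite and at least two, and $\widetilde\cN_c\setminus\widetilde\cA_c$ is totally disconnected.
\end{itemize}
These are the usual hypotheses of Mather's and of Arnold's mechanism \cite{Ber,BKZ}. Let $\Omega_{\rm M}$ be the set of classes of type (M), which is open. Let $\Omega$ be the set of classes of type (M) or (A).

\begin{main}
In the setting above, the following statements hold.
\begin{itemize}
\item[(i)] Let $Q\subset H_1(M;\R)$ be compact. Suppose that $\partial\beta(Q)$ lies in a connected component of $\Omega_{\rm M}$ that contains $0$. Then, for all small $\l>0$ and {\em every} $\rho\in Q$, there is a compact $f_\l$-invariant set $\Sigma_{\l,\rho}\subset\cW_\l$ with the following properties.
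\begin{itemize}
\item[a)] It is a Lipschitz graph over a subset of $M$, with a constant independent of $\l$ and $\rho$.
\item[b)] Its trajectories minimize $\int e^{\l t}L_\l\,dt$, between any two integer times, among $C^0$-close curves with the same endpoints.
\item[c)] It carries an invariant probability measure with rotation vector exactly $\rho$.
\item[d)] As $\l\to0$, it accumulates only on $\bigcup_{c\in\partial\beta(\rho)}\widetilde\cN_c$.
\end{itemize}
\item[(ii)] Let $K\subset\Omega$ be compact and connected, with $0\in K$. For small $\l>0$ there are uniformly bounded compact invariant sets $\Lambda_\l\subset\cW_\l$ with the following properties.
\begin{itemize}
\item[a)] Given $\e>0$, if $\l$ is small enough then every point of the convex hull of $\partial\a(K)$ is within $\e$ of the rotation vector of an invariant measure on $\Lambda_\l$.
\item[b)] Given neighbourhoods of the conservative Mather sets of finitely many classes of $K$, if $\l$ is small enough then orbits of $\Lambda_\l$ visit them in any prescribed bi-infinite order.
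\item[c)] If $\partial\a(K)$ is not a single point, there is $\delta>0$ such that, for all small $\l>0$ and every $x\in M$,
$$h_{\rm top}(f_\l|\Lambda_\l)\ge\delta,\qquad \dim_H(\cW_\l\cap T^*_xM)\ge\delta,\qquad \dim_H\cW_\l\ge n+\delta.$$
\end{itemize}
\item[(iii)] If $\l>0$ and $H_\l$ is $C^\infty$, then $\cW_\l$ is contained in the Birkhoff attractor $\cB_\l$ of $f_\l$ defined in \cite{AHV}.
\end{itemize}
\end{main}

\begin{remark}
{\it i}) For $M=\T$, a class is of type (M) exactly when no rotational invariant circle has this class \cite{Ber}. The components of $\Omega_{\rm M}$ then correspond to Birkhoff's zones of instability, and (i) applies to every $\rho$ strictly between the rotation numbers of the two boundary circles. This is the conclusion that the theorems of Birkhoff and Le Calvez give for weak dissipation.

{\it ii}) No hyperbolicity is assumed. In particular, the sets in (i) do not come from the continuation of hyperbolic sets.

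{\it iii}) By (ii,c) and (iii), the Birkhoff attractor is not a countable union of $n$-dimensional submanifolds, and it meets every fibre in an uncountable set. This plays the role of Charpentier's theorem in higher dimension.

{\it iv}) Hypothesis (M) cannot be weakened to the absence of invariant Lagrangian graphs, and the assumption in (ii,c) cannot be dropped; see Example \ref{ex:sharp}.

{\it v}) The theorem is perturbative in $\l$, unlike Le Calvez's intermediate value statement. It is meant for maps and time-dependent flows: if $H_0$ is autonomous, conservation of energy forces $\partial\a(K)=\{0\}$. See Remark \ref{rem:aut} for the autonomous case.
\end{remark}

\subsection*{Organization of the article}
Section \ref{sec:action} collects the variational facts we need. Part (i) is proved in Section \ref{sec:AM}. In Section \ref{sec:trans} we construct transitions between cohomology classes, and in Section \ref{sec:global} we deduce part (ii). Part (iii) is proved in Section \ref{sec:birk}. Section \ref{sec:ex} contains the applications to standard maps in any dimension and to nearly integrable systems.

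\section{Discounted action and weak KAM theory}\label{sec:action}

\subsection{Minimizers of the discounted action}
The Lagrangian $e^{\l(t-1)}L_\l$ is Tonelli, and its Euler-Lagrange equation is equivalent to \eqref{motion}. The classical theory therefore applies (see \cite{Mat91} and \cite[Section 1 and the appendices]{Ber}). The function $A_{\l,c}(x,y)$ is continuous in all its arguments, and its minimizers are trajectories. For $c$ in a bounded set and $\l\in[0,1]$, these trajectories have uniformly bounded momenta, and the functions $A_{\l,c}$ are uniformly semiconcave, hence uniformly Lipschitz. The same holds on each finite cover of $M$.

\begin{lemma}\label{lem:var}
Let a minimizer for $A_{\l,c}(x,y)$ have initial momentum $p^0$ and final momentum $p^1$, so that $f_\l(x,p^0)=(y,p^1)$.
\begin{itemize}
\item[(a)] If $v$ is semiconcave and $bv+A_{\l,c}(\cdot,y)$ has a local minimum at $x$, then $v$ is differentiable at $x$ and $p^0=\om_c+dv(x)$.
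\item[(b)] If $v$ is differentiable at $y$ and $v-A_{\l,c}(x,\cdot)$ has a local maximum at $y$, then $p^1=b\,\om_c+dv(y)$.
\item[(c)] If $g$ is smooth and $b\big(A_{\l,c}(x,\cdot)+g\big)+A_{\l,c'}(\cdot,y')$ has a local minimum at $y$, then every minimizer for $A_{\l,c'}(y,y')$ starts with momentum
$$p^1+\om_{c'-bc}+dg(y).$$
\end{itemize}
\end{lemma}

\begin{proof}
By the first variation formula, $b(\om_c-p^0)$ is a superdifferential of $A_{\l,c}(\cdot,y)$ at $x$, and $p^1-b\om_c$ is a superdifferential of $A_{\l,c}(x,\cdot)$ at $y$. This gives (b). At a local minimum of a sum of semiconcave functions, each summand is differentiable and the differentials add up to zero. This gives (a) and (c).
\end{proof}

In particular, for semiconcave $u$,
\begin{equation}\label{evol}
\cG(bc,T_{\l,c}u)\subset f_\l\big(\cG(c,u)\big).
\end{equation}
Hence the union defining $\cW_\l$ is increasing, and $f_\l(\cW_\l)=\cW_\l$.

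\subsection{The conservative limit}
Let $A_c^k(x,y)$ be the minimum of $\sum A_c(x_j,x_{j+1})$ over chains with $k$ steps from $x$ to $y$. The {\it Peierls barrier} is $h_c=\liminf_k\big(A_c^k+k\a(c)\big)$. The projected Aubry set is $\cA_c=\{x:h_c(x,x)=0\}$, and its {\it static classes} are defined by the relation $h_c(x,y)+h_c(y,x)=0$. They are compact, and their lifts to $\widetilde\cA_c$ are invariant. We use the following standard facts \cite[Sections 3 and 4]{Ber}, \cite{Fat}.

\begin{itemize}
\item[w.1)] Pairs $(c,u)$, with $c$ in a compact set and $u$ a weak KAM solution of class $c$ with $\min u=0$, form a compact set. The functions $A_c^k+k\a(c)$ are uniformly bounded and uniformly Lipschitz.
\item[w.2)] The barrier satisfies the triangle inequality, and each $h_c(x,\cdot)$ is a weak KAM solution. Every solution $w$ satisfies $w(y)\le w(x)+h_c(x,y)$ and
$$w(y)=\min_{q\in\cA_c}\big(w(q)+h_c(q,y)\big).$$
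\item[w.3)] For every $\e>0$ there are $1\le N\le N'$ such that $\min_{N\le k\le N'}\big(A_c^k+k\a(c)\big)$ is uniformly within $\e$ of $h_c$.
\item[w.4)] If $w$ is a solution and $w(y)+h_c(y,x)=w(x)$ for some $x$, then $y\in\cI(c,w)$.
\end{itemize}
Fact w.3 follows from w.1 and Dini's theorem. For w.4, note that arbitrarily long chains from $y$ to $x$ have total defect tending to zero. A limit is a forward chain from $y$ with zero defects, and a backward one exists from every point.

\begin{lemma}\label{lem:loc}
Let $u$ be a weak KAM solution of class $c$, and $U$ an open neighbourhood of $\cI(c,u)$. There are $N\in\N$ and $\delta>0$ such that, if all the defects of a chain $x_{-N},\dots,x_N$ are at most $\delta$, then $x_0\in U$.
\end{lemma}

\begin{proof}
Otherwise a diagonal argument gives a bi-infinite chain with zero defects and $x_0\notin U$.
\end{proof}

Together with w.1, this shows that $\Omega_{\rm M}$ is open. Note also that an acyclic set has an open neighbourhood $U$ with a linear family of smooth functions $g_c:M\to\R$ such that
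\begin{equation}\label{hide}
\om_c+dg_c=0\quad\text{on }U,\qquad\text{for all }c\in H^1(M;\R).
\end{equation}
To obtain it, cut off primitives of the forms of a basis.

\section{The Aubry-Mather sets}\label{sec:AM}

In this section we prove part (i). The drift must vanish near the minimizing orbits, which themselves depend on the drift. We therefore choose the drift, together with the cohomology class, by a fixed point argument.

\subsection{A family of drifts}
Fix a compact set $C\subset\Omega_{\rm M}$. Let $\cS$ be the compact set of pairs $(c,u)$, where $c\in C$ and $u$ is a weak KAM solution of class $c$ with $\min u=0$. On pairs we use the distance $\max(|c-c'|,\|u-u'\|_\infty)$.

By compactness we can cover $\cS$ by finitely many open balls $O_i$, with centres $(c_i,u_i)\in\cS$ and radii $r_i$, chosen as follows. The set $\cI(c_i,u_i)$ has an open neighbourhood $U_i$ with functions $g^i_c$ as in \eqref{hide}. Lemma \ref{lem:loc} gives constants $N_i,\delta_i$ for $U_i$. The radius is so small that
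\begin{equation}\label{radius}
4r_i+\|A_c-A_{c_i}\|_\infty+|\a(c)-\a(c_i)|\le\delta_i/2\qquad\text{if }|c-c_i|\le2r_i.
\end{equation}
Let $N=\max N_i$. Let $\psi=(\psi_i)$ be a continuous map from $\bigcup O_i$ to the standard simplex $\Delta$, with $\psi_i>0$ exactly on $O_i$.

For $\xi=(c,\nu)\in C\times\Delta$, put $g_\xi=\sum\nu_ig^i_c$. For $\l>0$, the map $u\mapsto T_{\l,c}u+(1-b)g_\xi$ is a contraction. Normalizing its fixed point, we obtain a function $u_\xi$ and a constant $a_\xi$, both continuous in $\xi$, with
\begin{equation}\label{stat}
u_\xi=T_{\l,c}u_\xi+(1-b)g_\xi+a_\xi,\qquad\min u_\xi=0.
\end{equation}
The functions $u_\xi$ are semiconcave uniformly in $\l$ and $\xi$. Any limit of \eqref{stat} as $\l\to0$ has the form $u=T_cu+a$, which forces $a=\a(c)$. Thus, uniformly in $\xi$,
\begin{equation}\label{limit}
{\rm dist}\big((c,u_\xi),\cS\big)\to0,\qquad a_\xi-\a(c)\to0\qquad(\l\to0).
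\end{equation}
In particular, $\psi(c,u_\xi)$ is defined for small $\l$.

Call a chain {\it $\xi$-calibrated} if each of its steps $x\to y$ satisfies
\begin{equation}\label{step}
v'(y)=b\,v(x)+A_{\l,c}(x,y)+(1-b)g_\xi(y)+a_\xi
\end{equation}
with $v=v'=u_\xi$. Every point is the end of an infinite backward calibrated chain. Let $f_\xi$ be the map $f_\l$ followed by the translation
$$(x,p)\longmapsto\big(x,\ p+(1-b)(\om_c+dg_\xi)(x)\big).$$
By Lemma \ref{lem:var}, $u_\xi$ is differentiable at every point of a calibrated chain except possibly the last one. At the points of differentiability, the lifts $z_j=(x_j,\om_c+du_\xi(x_j))$ form an orbit of $f_\xi$.

Let $\Sigma_\xi$ be the set of lifts of points of bi-infinite $\xi$-calibrated chains. It is non-empty, compact and $f_\xi$-invariant. At $x_0$, the semiconcave function $u_\xi$ is touched from below by the semiconvex function ${\rm const}-b^{-1}A_{\l,c}(\cdot,x_1)$. Hence $\Sigma_\xi$ is a Lipschitz graph with a uniform constant \cite[Appendix A]{Ber}.

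Let $\cR(\xi)$ be the set of vectors $\int D_\l\,d\mu$, where $\mu$ ranges over the $f_\xi$-invariant probability measures on $\Sigma_\xi$. It is non-empty, compact and convex. Calibration passes to the limit, so the correspondence $\cR$ has a closed graph.

\begin{lemma}\label{lem:rot}
For each fixed $c'\in H^1(M;\R)$, uniformly in $\xi=(c,\nu)$ and $\rho'\in\cR(\xi)$,
$$\langle c'-c,\rho'\rangle\le\a(c')-\a(c)+o(1)\qquad(\l\to0).$$
\end{lemma}

\begin{proof}
Let $\mu$ realize $\rho'$. Integrate \eqref{step} against $\mu$, and use \eqref{limit} and the bound on the momenta. We get
$$\int\bA_0(\g_z)\,d\mu-\langle c,\rho'\rangle=-\a(c)+o(1).$$
If $u'$ is a weak KAM solution of class $c'$, then
$$\bA_0(\g_z)-\langle c',D_\l(z)\rangle\ge u'(\pi f_\xi z)-u'(\pi z)-\a(c').$$
Integrating this inequality and subtracting gives the claim.
\end{proof}

\subsection{Drifts that vanish along their minimizers}

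\begin{lemma}\label{lem:hide}
For small $\l$ the following holds for every $i$. Suppose that each step of a chain satisfies \eqref{step} for some $\xi=(c,\nu)$, $v$ and $v'$, which may depend on the step, with
$$|c-c_i|,\ \|v-u_i\|_\infty,\ \|v'-u_i\|_\infty\le2r_i.$$
Then every point of the chain with at least $N$ predecessors and $N$ successors lies in $U_i$.
\end{lemma}

\begin{proof}
By \eqref{radius} and \eqref{limit}, each defect with respect to $(c_i,u_i)$ is at most $\delta_i/2+o(1)$. Apply Lemma \ref{lem:loc}.
\end{proof}

From now on $\l$ is small and fixed. We call $\xi=(c,\nu)$ {\it admissible} if $\nu=\psi(c,u_\xi)$. In that case put $V_\xi=\bigcap_{\nu_i>0}U_i$. By \eqref{hide}, the form $\om_c+dg_\xi$ vanishes on $V_\xi$. By Lemma \ref{lem:hide}, a backward calibrated chain $(x_j)_{j\le0}$ lies in $V_\xi$ for $j\le-N$. Therefore
\begin{equation}\label{true}
\pi(\Sigma_\xi)\subset V_\xi,\qquad f_\xi=f_\l\ \text{ on }\Sigma_\xi .
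\end{equation}
So $\Sigma_\xi$ is invariant under the original map. It remains to place it in $\cW_\l$ and to prescribe its rotation vector.

We call an admissible $\xi$ {\it attached} if $f_\xi^{-N}\big(\cG(c,u_\xi)\big)\subset\cW_\l$. In that case $\Sigma_\xi\subset\cW_\l$. If $c=0$, then $g_\xi=0$, $f_\xi=f_\l$ and $u_\xi-u_\l$ is constant, so every admissible $\xi$ with $c=0$ is attached.

\begin{proposition}\label{prop:att}
The property of being attached is locally constant on the set of admissible parameters.
\end{proposition}

\begin{proof}
Let $\xi_*=(c_*,\nu_*)$ be admissible. Let $J$ be the set of $i$ such that $(c_*,u_{\xi_*})$ lies in the closed ball of centre $(c_i,u_i)$ and radius $r_i$, and put $V=\bigcap_{i\in J}U_i$. Let $\xi'=(c',\nu')$ and $\xi''=(c'',\nu'')$ be admissible and close to $\xi_*$. Their nonzero weights have indices in $J$, so
\begin{equation}\label{both}
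\om_{c'}+dg_{\xi'}=\om_{c''}+dg_{\xi''}=0\quad\text{on }V.
\end{equation}
Assuming that $\xi'$ is attached, we show that $\xi''$ is attached. Define
$$v_0=u_{\xi'}+g_{\xi''}-g_{\xi'},\qquad v_{k+1}=T_{\l,c''}v_k+(1-b)g_{\xi''}+a_{\xi''}.$$
Then $\|v_k-u_{\xi''}\|_\infty\le b^k\|v_0-u_{\xi''}\|_\infty$. Hence, if $\xi'$ and $\xi''$ are close enough to $\xi_*$, the function $u_{\xi'}$ and all the $v_k$ are within $2r_i$ of $u_i$, for every $i\in J$.

Let $x$ be a point of differentiability of $u_{\xi''}$, and let $k\ge N$. Choose a chain $x_0,\dots,x_k=x$ realizing $v_k(x)$, and extend it backwards from $x_0$ by a $\xi'$-calibrated chain. Lemma \ref{lem:hide} gives $x_j\in V$ for all $j\le k-N$.

For $0\le j<k$, let $z_j$ be the initial condition of a minimizing arc from $x_j$ to $x_{j+1}$. By Lemma \ref{lem:var}(a) and \eqref{both}, the momentum of $z_0$ is
$$\om_{c''}+dv_0(x_0)=\om_{c'}+du_{\xi'}(x_0).$$
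So $z_0\in\cG(c',u_{\xi'})$. Its backward $f_{\xi'}$-orbit lies above $V$, and is therefore an $f_\l$-orbit. Since $\xi'$ is attached and $\cW_\l$ is invariant, $z_0\in\cW_\l$. By Lemma \ref{lem:var}(c) and \eqref{both}, the momentum does not jump at $x_j$ for $0<j\le k-N$. Hence $z_{k-N}\in\cW_\l$.

Now let $k\to\infty$. Along a subsequence, the last $N$ arcs converge to the arcs of a $\xi''$-calibrated chain ending at $x$. So $z_{k-N}$ converges to $f_{\xi''}^{-N}(x,\om_{c''}+du_{\xi''}(x))$, which therefore lies in the closed set $\cW_\l$.
\end{proof}

\subsection{Proof of part (i)}
By compactness of $Q$, it is enough to treat all $\rho$ in a neighbourhood of a given $\rho_0\in Q$. The function $\a-\langle\cdot,\rho_0\rangle$ attains its minimum exactly on $\partial\beta(\rho_0)$. Fix $c_*$ in this set. For small $\kappa>0$, the compact convex set
$$K_*=\{c:\ \a(c)-\langle c,\rho_0\rangle\le\a(c_*)-\langle c_*,\rho_0\rangle+3\kappa\}$$
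lies in $\Omega_{\rm M}$. We define a continuous family of compact convex sets $K_s\subset\Omega_{\rm M}$. For $s\in[0,1]$, $K_s$ is a point moving from $0$ to $c_*$. For $s\in[1,2]$, $K_s=c_*+(s-1)(K_*-c_*)$. We apply the preceding construction to $C=\bigcup_sK_s$.

Identify $H_1$ with $H^1$ by a Euclidean structure, and let $P_s$ be the nearest point projection onto $K_s$. Let $X=B\times\Delta\times B$, where $B$ is a closed ball containing $C$ and all the sets $\cR(\xi)$. Define
$$F_s(c,\nu,\rho')=\{P_s(c+\rho-\rho')\}\times\{\psi(P_sc,u_{(P_sc,\nu)})\}\times\cR(P_sc,\nu).$$
This correspondence has a closed graph and non-empty convex values. At a fixed point, $c\in K_s$, the parameter $\xi=(c,\nu)$ is admissible, $\rho'\in\cR(\xi)$, and
\begin{equation}\label{VI}
\langle c'-c,\rho-\rho'\rangle\le0\qquad\text{for all }c'\in K_s.
\end{equation}

We claim that $F_2$ has an attached fixed point. The argument is that of Browder's continuation theorem \cite{Bro}. By Proposition \ref{prop:att}, the set of pairs $(s,y)$ with $y\in F_s(y)$ is the disjoint union of two compact sets: $Z_+$, where $\xi$ is attached, and $Z_-$, where it is not. Choose a continuous $\sigma:[0,2]\times X\to[0,2]$ equal to $2$ on $Z_+$ and to $0$ on $Z_-$. Kakutani's theorem gives a fixed point of $(s,y)\mapsto\{\sigma(s,y)\}\times F_s(y)$. If it were in $Z_-$, then $s=0$ and $c=0$, so $\xi$ would be attached. Hence it lies in $Z_+$ and has $s=2$, as claimed.

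Suppose that $c\in\partial K_*$ at this fixed point. For small $\l$, Lemma \ref{lem:rot} gives
$$\langle c_*-c,\rho'\rangle\le\a(c_*)-\a(c)+\kappa=\langle c_*-c,\rho_0\rangle-2\kappa .$$
This contradicts \eqref{VI} as soon as $|\rho-\rho_0|\,{\rm diam}K_*<2\kappa$. So $c$ is interior to $K_*$, and \eqref{VI} gives $\rho'=\rho$. Set $\Sigma_{\l,\rho}=\Sigma_\xi$. By \eqref{true}, it is an invariant subset of $\cW_\l$ satisfying a) and c).

To prove b), let $\g$ be a trajectory of $\Sigma_\xi$ on an interval with integer endpoints, and let $\g_j$ be its part on $[j,j+1]$. By calibration, $\g$ minimizes
$$\sum_jb^{-(j+1)}\Big(\bA_\l(\g_j)-b\int_{\g_j}\om_c+(1-b)g_\xi(\g(j+1))\Big)$$
among curves with the same endpoints. The terms $\bA_\l$ add up to $\int e^{\l t}L_\l\,dt$. Deform $\g$ slightly, so that each $\g(j)$ moves along a short path $e_j\subset V_\xi$. The other terms change by $(1-b)\sum_jb^{-j}\int_{e_j}(\om_c+dg_\xi)=0$. This proves b).

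Finally, as $\l\to0$, every limit $(c,u)$ of the pairs $(c,u_\xi)$ lies in $\cS$. Lemma \ref{lem:rot} gives $\rho\in\partial\a(c)$, that is, $c\in\partial\beta(\rho)$. Calibrated chains and their arcs converge to those of $\widetilde\cI(c,u)$. This proves d). \qed

\begin{remark}\label{rem:aut}
The basic step also applies to the autonomous flows of \cite{MS}. Suppose that a single class $c$ has a representative $\eta$ vanishing near $\pi(\widetilde\cN_c)$. Consider the Aubry set, in the sense of \cite{MS}, of the system with $\dot p=-\partial_xH-\l(p-\eta)$. By the compactness argument used for \eqref{limit}, it accumulates only on $\widetilde\cN_c$ as $\l\to0$. For small $\l$ it is therefore an invariant Lipschitz graph of the flow \eqref{motion}.
\end{remark}

\section{Transitions between cohomology classes}\label{sec:trans}

We now show that, in $\Omega$, the orbits of $f_\l$ carry a pseudograph of one class to a pseudograph of any nearby class, in a time independent of $\l$. For $\l=0$ this is Bernard's forcing relation \cite{Ber}. Its definition does not give stability under perturbation, so we first put both mechanisms in a form that does.

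Let $w$ be a weak KAM solution of class $c$. On a finite connected cover $\widehat M$ we keep the same notation for the lifts of $w$ and of the forms $\om_c$, and we write $h$ for the barrier of class $c$ of the lifted system. A {\it gate} for $(c,w)$ consists of such a cover and of non-empty compact sets $Y_1,\dots,Y_r\subset\widehat M$ with two properties. First, one of the $Y_j$ is acyclic. Second, for every $x\in\widehat M$, every minimizer on $\prod Y_j$ of
$$F_x(y)=w(y_1)+h(y_1,y_2)+\dots+h(y_{r-1},y_r)+h(y_r,x)$$
lies in $\prod{\rm int}\,Y_j$. By compactness, a gate has a {\it margin} $m>0$: we have $F_x(y)\ge\min F_x+m$ whenever some $y_j$ lies in $\partial Y_j$.

\begin{lemma}\label{lem:gate}
If $c\in\Omega$, every weak KAM solution of class $c$ has a gate.
\end{lemma}

\begin{proof}
In case (M), take $\widehat M=M$, $r=1$, and an acyclic compact neighbourhood $Y_1$ of $\cI(c,w)$. By w.2, $\min F_x=w(x)$. By w.4, all minimizers lie in $\cI(c,w)$.

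In case (A) we work on the given cover, following the ideas of \cite{CP} and \cite[Section 9]{Ber}. Pick a point $q_i$ in each static class $S_i$, and put $h_i=h(q_i,\cdot)$. By w.2,
\begin{equation}\label{rep}
w=\min_i\big(w(q_i)+h_i\big),\qquad h(y,y')=\min_i\big(h(y,q_i)+h_i(y')\big).
\end{equation}
Each solution $v$ defines a partial order on the indices: $i\preceq j$ if $v(q_j)=v(q_i)+h(q_i,q_j)$. Let the index $1$ be minimal for the order of $w$. On $S_1$, the first minimum in \eqref{rep} is then attained only at $i=1$, so
\begin{equation}\label{near1}
w=w(q_1)+h_1\quad\text{near }S_1.
\end{equation}
Among the other indices, let $2$ be minimal for the order of $h_1$. Then the set
$$E=\{y:\ h(q_1,y)+h(y,q_2)=h(q_1,q_2)\}$$
meets $\cA_c$ exactly in $S_1\cup S_2$, and $E\subset\cI(c,h_1)$ by w.4.

There is a point $z\in E\setminus\cA_c$. Indeed, take long chains from $q_1$ to $q_2$ whose actions $\sum(A_c+\a(c))$ tend to $h(q_1,q_2)$. All their points approach $E$, and their defects with respect to $h_1$ tend to zero. If $E=S_1\cup S_2$, we get in the limit a step with zero defect from $S_1$ to $S_2$. But such a step is determined by $dh_1$ at its initial point, so it stays in the invariant class $S_1$.

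Next, $h(z,q_i)+h(q_i,q_2)>h(z,q_2)$ for $i\ne2$. To see this, suppose that equality holds and add $h(q_1,z)$ to both sides. The triangle inequality gives $q_i\in E$, so $i=1$. Then $h(q_1,z)+h(z,q_1)=0$, contrary to $z\notin\cA_c$. By \eqref{rep} it follows that
\begin{equation}\label{near2}
h(y,y')=h(y,q_2)+h_2(y')\quad\text{for $(y,y')$ near }\{z\}\times S_2.
\end{equation}

Let $\cI$ be $\cI(c,h_1)$ or $\cI(c,h_2)$, and let $S\subset\cI$ be a static class or $\{z\}$. For small $\e$, the shell $\cI\cap\{\e\le d(\cdot,S)\le2\e\}$ misses $\cA_c$. It is thus compact and totally disconnected, by (A) and the graph property. So it splits into two disjoint compact sets containing, respectively, its points at distance $\e$ and at distance $2\e$ from $S$. Hence $S$ has arbitrarily small compact neighbourhoods whose boundaries miss $\cI$.

Choose in this way neighbourhoods $Y_1$ of $S_1$ and $Y_2$ of $z$ whose boundaries miss $\cI(c,h_1)$, and $Y_3$ of $S_2$ whose boundary misses $\cI(c,h_2)$. We take them so small that \eqref{near1} and \eqref{near2} apply and that $Y_2$ lies in a ball. Then $Y_2$ is acyclic, and
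\begin{align*}
F_x(y)-w(q_1)&=\big[h_1(y_1)+h(y_1,y_2)\big]+h(y_2,q_2)+\big[h_2(y_3)+h(y_3,x)\big]\\
&\ge h_1(y_2)+h(y_2,q_2)+h_2(x)\ \ge\ h_1(q_2)+h_2(x).
\end{align*}
Equality holds at $(q_1,z,q_2)$, hence at every minimizer. By w.4, a minimizer has $y_1,y_2\in\cI(c,h_1)$ and $y_3\in\cI(c,h_2)$. So it is interior.
\end{proof}

Let $K$ be as in part (ii), and fix a ball of $H^1(M;\R)$ containing its $2$-neighbourhood. For $c$ in this ball and $\l\in[0,1]$, the functions $A_{\l,c}(x,\cdot)$ have a common semiconcavity constant. Let $\cE$ be the compact set of functions $u$ with this constant and with $\min u=0$. Up to additive constants, which we ignore, $\cE$ contains every function of the form $\min_x\big(\varphi(x)+A_{\l,c}(x,\cdot)\big)$. In particular, it contains $u_\l$.

\begin{proposition}\label{prop:trans}
There are an open neighbourhood $\cO$ of $K$ and constants $\tau_*,R$ such that the following holds for all small $\l\ge0$. For all $c',c''\in\cO$ and $u\in\cE$, there is $v\in\cE$ such that every point of $\cG(c'',v)$ is the end of an orbit segment of $f_\l$ that starts on $\cG(c',u)$, has length at most $\tau_*$, and stays in $\{\|p\|\le R\}$.
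\end{proposition}

\begin{proof}
It suffices to prove this for $c',c''$ in a small ball around a given $c\in K$. Indeed, finitely many such balls cover $K$, their union is connected, and transitions can be concatenated.

For $u\in\cE$, put $w_u=\min_x\big(u(x)+h_c(x,\cdot)\big)$. This is a weak KAM solution, and it is $1$-Lipschitz as a function of $u$. It equals $\liminf_k\big(T_c^ku+k\a(c)\big)$, so its definition commutes with lifting to a finite cover. By compactness of $\cE$, it is enough to treat all $u$ with $\|u-u_*\|_\infty<m/10$, where $u_*\in\cE$ and $m$ is the margin of a gate for $(c,w_{u_*})$. We work on the cover of this gate. Let $Y_\iota$ be its acyclic set, with functions $g_{c}$ as in \eqref{hide}. Choose $N,N'$ as in w.3, with error $m/(10(r+1))$.

Consider times $0=t_0<t_1<\dots<t_{r+1}=\tau$ whose consecutive differences lie in $[N,N']$. Associate to them the classes
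$$c^i=b^ic'\quad(0\le i<t_\iota),\qquad c^i=b^{i-\tau}c''\quad(t_\iota\le i\le\tau).$$
Thus $c^i=bc^{i-1}$ except at $i=t_\iota$, where we put $\kappa=c^{t_\iota}-bc^{t_\iota-1}$. For a chain $x_0,\dots,x_\tau$ in $\widehat M$ with $x_{t_j}\in Y_j$ for $1\le j\le r$, define
$$\Phi=b^\tau u(x_0)+\sum_{i=0}^{\tau-1}b^{\tau-1-i}A_{\l,c^i}(x_i,x_{i+1})+b^{\tau-t_\iota}g_\kappa(x_{t_\iota})+\tau\a(c).$$
For $x\in M$, let $v(x)$ be the minimum of $\Phi$ over all such times and all such chains ending above $x$. The last step always has class $c''/b$, so $v\in\cE$.

There are finitely many choices of times. Hence, as $(\l,c',c'')\to(0,c,c)$, we have $\kappa\to0$, and $\Phi$ converges uniformly to $u(x_0)+\sum\big(A_c(x_i,x_{i+1})+\a(c)\big)$. Fix the endpoint $\hat x=x_\tau$ and the points $y_j=x_{t_j}$, and minimize $\Phi$ over the times and the remaining points. For $(\l,c',c'')$ close to $(0,c,c)$, the result differs from $F_{\hat x}(y)$ by at most $3m/10$. By definition of the margin, every minimizer for $v(x)$ therefore has $x_{t_j}\in{\rm int}\,Y_j$ for all $j$.

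So none of the constraints is active, and Lemma \ref{lem:var} applies to the minimizing arcs. The first arc starts on $\cG(c',u)$. The momentum does not jump at the times $i\ne t_\iota$. At time $t_\iota$ it jumps by $\om_\kappa+dg_\kappa$, which vanishes on $Y_\iota$. If $v$ is differentiable at $x$, the last arc ends with momentum $\om_{c''}+dv(x)$. Projecting to $M$, we obtain the required orbit segment. Its momenta are uniformly bounded, since only finitely many covers and a bounded set of classes occur.
\end{proof}

\section{Global behaviour: rotation set, entropy and dimension}\label{sec:global}

In this section we prove part (ii). A {\it free segment of type} $(c,\ell)$ is an orbit segment of $f_\l$, of length $\ell$, whose trajectory minimizes
$$\sum_{i=0}^{\ell-1}b^{\ell-1-i}\Big(\bA_\l(\g_i)-b^{i+1}\int_{\g_i}\om_c\Big)$$
among curves with the same endpoints. By Lemma \ref{lem:var}, every point of
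$$\cG\big(b^\ell c,\ T_{\l,b^{\ell-1}c}\cdots T_{\l,c}u\big)$$
is the end of a free segment of type $(c,\ell)$ that starts on $\cG(c,u)$. Enlarge $R$ so that it bounds the momenta of free segments with $c\in\cO$, and put
\begin{gather*}
\Lambda^-_\l=\{z\in\cW_\l:\ f_\l^{-j}z\in\{\|p\|\le R\}\text{ for all }j\ge0\},\\
\Lambda_\l=\bigcap_{k\ge0}f_\l^{-k}(\Lambda^-_\l).
\end{gather*}
Both sets are compact, and $\Lambda_\l$ is invariant. We say that an orbit {\it follows} a sequence of types if it consists of free segments of these types, separated by at most $\tau_*$ iterates.

\begin{lemma}\label{lem:itin}
Fix a finite set of types $(c,\ell)\in\cO\times\N$, and let $\l>0$ be small. Every bi-infinite sequence of these types is followed by an orbit in $\Lambda_\l$. Every left-infinite sequence is followed, for each $x\in M$, by the backward orbit of a point of $\Lambda_\l^-\cap T_x^*M$.
\end{lemma}

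\begin{proof}
For small $\l$, we have $b^\ell c\in\cO$ for each of the types. Given a finite sequence, start from $\cG(0,u_\l)$ and alternate the transitions of Proposition \ref{prop:trans} with free evolutions. We obtain a pseudograph each of whose points ends an orbit segment in $\cW_\l\cap\{\|p\|\le R\}$ that follows the sequence. Its projection is dense in $M$. All the conditions are closed and the transition times are bounded, so a diagonal argument concludes the proof.
\end{proof}

\begin{lemma}\label{lem:free}
Let $c\in\cO$.
\begin{itemize}
\item[(a)] Suppose that $\a$ is differentiable at $c$, and let $\e>0$. For all large $k$ and all $\ell\ge k$, if $\l$ is small enough then the mean of $D_\l$ over any $k$ consecutive steps of a free segment of type $(c,\ell)$ is within $\e$ of $d\a(c)$.
\item[(b)] Let $\cU$ be an open neighbourhood of the conservative Mather set of class $c$. There is $\ell$ such that, for small $\l$, every free segment of type $(c,\ell)$ meets $\cU$.
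\end{itemize}
\end{lemma}

\begin{proof}
Fix $\ell$, and consider $k$ consecutive steps $\g_i$ of a free segment, going from $x$ to $y$. They minimize with fixed endpoints. As $\l\to0$, the weights tend to $1$, so by w.1
\begin{equation}\label{almost}
\sum_i\Big(\bA_0(\g_i)-\int_{\g_i}\om_c\Big)\le A_c^k(x,y)+1\le-k\a(c)+C_1,
\end{equation}
with $C_1$ independent of $k$ and $\ell$. For $|c'-c|\le1$, the same sum with $c'$ in place of $c$ is at least $-k\a(c')-C_2$. Hence the mean $\rho'$ of $D_\l$ satisfies
$$\langle c'-c,\rho'\rangle\le\a(c')-\a(c)+(C_1+C_2)/k.$$
Taking $c'-c$ to be plus or minus a small multiple of each vector of a basis gives (a).

If (b) fails, there are free segments avoiding $\cU$, with $\ell\to\infty$ and $\l\to0$, that satisfy \eqref{almost} with $k=\ell$. A limit of their empirical measures is $f_0$-invariant and has mean $c$-action at most $-\a(c)$. It is thus a Mather measure giving no mass to $\cU$, which is absurd.
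\end{proof}

\begin{proof}[Proof of {\rm(ii,a)} and {\rm(ii,b)}]
Property b) follows from Lemmas \ref{lem:itin} and \ref{lem:free}(b).

For a), let $\a$ be differentiable at $c\in\cO$, and take an orbit that follows the constant sequence $(c,k)$, with $k$ much larger than $\tau_*$. By Lemma \ref{lem:free}(a), any limit of its empirical measures has a rotation vector close to $d\a(c)$, once $\l$ is small. Since $\cO$ is an open neighbourhood of $K$, the set $\partial\a(K)$ lies in the closed convex hull of these differentials \cite[Theorem 25.6]{Roc}. Finitely many of them suffice up to an error $\e/2$. As the rotation vectors of measures on $\Lambda_\l$ form a convex set, a) follows.
\end{proof}

\begin{proof}[Proof of {\rm(ii,c)}]
By the last argument, there are $c^\pm\in\cO$ at which $\a$ has different differentials. Choose $\zeta\in H^1(M;\R)$ and $a\in\R$ with $\langle\zeta,d\a(c^\pm)\rangle=a\pm2$. Take $k$ as in Lemma \ref{lem:free}(a), for both classes, with $\e=1/|\zeta|$. Put
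$$\chi(z)=\frac1k\sum_{j=1}^k\langle\zeta,D_\l(f_\l^{-j}z)\rangle,\qquad G=\tau_*+k.$$
For $\sigma\in\{0,1\}^{\N}$, let $\ell_j=(1+4\sigma_j)G$. Going backwards in time, prescribe the types
$$(c^+,k+\ell_1),\quad(c^-,k+\ell_2),\quad(c^+,k+\ell_3),\quad\dots$$
Only four types occur. So, for small $\l$ and any $x\in M$, Lemma \ref{lem:itin} gives points $z_\sigma\in\Lambda_\l^-\cap T_x^*M$ whose backward orbits follow these sequences.

Let $t_j$ be the backward time at which the $j$-th free segment is entered. Then
$$t_1=0,\qquad 0<t_{j+1}-t_j-\ell_j\le G,\qquad t_{j+1}\le6Gj.$$
On the interval $I_j=[t_j,t_j+\ell_j]$, the quantity $\chi(f_\l^{-t}z_\sigma)$ is at least $a+1$ if $j$ is odd, and at most $a-1$ if $j$ is even.

We claim that, if $|\chi(f_\l^{-t}z_\sigma)-\chi(f_\l^{-t}z_{\sigma'})|<2$ for $0\le t\le6Gq$, then $\sigma_j=\sigma'_j$ for $j\le q$. We first show by induction that $|t_j-t'_j|\le G$ for $j\le q+1$. Suppose that this holds for some $j\le q$ but that, say, $t'_{j+1}>t_{j+1}+G$. Then
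$$t'_j\le t_j+G<t_{j+1}<t'_{j+1}-G\le t'_j+\ell'_j .$$
So $t_{j+1}\in I_{j+1}\cap I'_j$, and at this time the two values of $\chi$ differ by at least $2$. This contradiction completes the induction. It follows that $|\ell_j-\ell'_j|\le3G$ for $j\le q$, and hence $\sigma_j=\sigma'_j$, as claimed.

The maps $\chi$ and $f_\l^{-1}$ are Lipschitz on $\Lambda^-_\l$, with a constant $\Gamma\ge2$ independent of $\l$. By the claim, $\Lambda_\l^-$ contains $2^q$ points whose backward orbits are $2/\Gamma$-separated within time $6Gq$. The entropy of $f_\l^{-1}$ on $\Lambda_\l^-$ equals its entropy on the maximal invariant subset $\Lambda_\l$. Therefore
$$h_{\rm top}(f_\l|\Lambda_\l)\ge\frac{\log2}{6G}.$$

The claim also shows that, if $d(z_\sigma,z_{\sigma'})<2\Gamma^{-1-6Gq}$, then $\sigma$ and $\sigma'$ share their first $q$ symbols. So a cover of $\{z_\sigma\}$ by small sets yields a cover of $\{0,1\}^\N$ by cylinders, whose Bernoulli measures add up to at least $1$. It follows that the Hausdorff measure of $\Lambda_\l^-\cap T^*_xM$ in dimension
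$$\delta'=\frac{\log2}{6G\log\Gamma}$$
is bounded below by a positive constant independent of $x$. Eilenberg's inequality \cite[2.10.25]{Fed}, applied to $\pi$, shows that $\Lambda^-_\l$ has positive $(n+\delta')$-dimensional measure. We take $\delta=\min\big(\delta',\log2/(6G)\big)$.
\end{proof}

\begin{remark}\label{rem:open}
In Sections \ref{sec:trans} and \ref{sec:global}, all the choices are made for $H_0$. After that, we use only that $\l$ is small and that the actions and maps of $H_\l$ are close to those of $H_0$. Hence (ii,c), and (ii,a) for a given $\e$, persist when a sufficiently $C^2$-small function is added to the whole family, provided the flows remain complete.
\end{remark}

\section{The Birkhoff attractor}\label{sec:birk}

For autonomous Hamiltonians, part (iii) follows from \cite{AHV}. We give a short argument that covers the time-dependent case. It relies on the following facts about exact Lagrangians equipped with a primitive of the Liouville form (branes).

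\begin{itemize}
\item[b.1)] The map $f_\l$ contracts the spectral metric on branes. The iterates of the zero section $\mathcal L_0$ converge, in the completion, to a fixed point $\mathcal L_\infty$. By definition, $\cB_\l$ is the $\g$-support of $\mathcal L_\infty$, which is closed and invariant \cite[Section 3]{AHV}.
\item[b.2)] The flow of a compactly supported Hamiltonian acts by isometries on the completion. It fixes $\mathcal L_\infty$ if the Hamiltonian vanishes on $\cB_\l$ \cite[Section 2]{AHV}.
\item[b.3)] The graph selector $\mathcal L\mapsto{\rm sel}(\mathcal L)\in C(M)$ is Lipschitz for the spectral metric. For the image of $\mathcal L_0$ under a Tonelli flow, it equals the minimal action. This is Joukovskaia's theorem; see \cite{Roos} and \cite[Section 5]{AHV}. It applies to \eqref{motion}, which becomes a Tonelli Hamiltonian system in the variable $e^{\l t}p$.
\end{itemize}

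\begin{proof}[Proof of part {\rm(iii)}]
By b.1 and b.3, ${\rm sel}(\mathcal L_\infty)=\lim_kT_{\l,0}^k0=u_\l$. It is enough to show that $\cG(0,u_\l)\subset\cB_\l$. Suppose that $z=(x,du_\l(x))\notin\cB_\l$. Choose a smooth $\Theta\ge0$ with $\Theta(z)>0$, supported in a small ball disjoint from $\cB_\l$, and let $\varphi^\e$ be its Hamiltonian flow.

Let $\Psi_t$ be the flow of \eqref{motion} from time $t$ to time $1$, and put
$$H^\e=H_\l+\e\,e^{\l(1-t)}\,\Theta\circ\Psi_t .$$
For small $\e>0$ this Hamiltonian is Tonelli, and its time-one map with friction $\l$ is $\varphi^\e\circ f_\l$. The two resulting primitives on $\varphi^\e f_\l^{k+1}(\mathcal L_0)$ coincide, since they agree outside the support of $\Theta$. Let $T^\e$ be the operator $T_{\l,0}$ associated with $H^\e$. By b.2 and b.3,
$$u_\l={\rm sel}(\varphi^\e\mathcal L_\infty)=\lim_k{\rm sel}\big(\varphi^\e f_\l^{k+1}(\mathcal L_0)\big)=\lim_kT^\e T_{\l,0}^k0=T^\e u_\l .$$

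On the other hand, by Lemma \ref{lem:var}(b) the arc $\g$ realizing $T_{\l,0}u_\l(x)$ is the trajectory ending at $z$. We have $H^\e\ge H_\l$ everywhere, with strict inequality along this trajectory. By strict convexity, the Lagrangian of $H^\e$ is strictly smaller than $L_\l$ along $\g$. Hence $T^\e u_\l(x)<u_\l(x)$, a contradiction.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[{\bf Dissipative standard maps in any dimension}]\label{ex:std}
Let $V:\T^n\to\R$ be smooth, with $\T=\R/\mathbb Z$, and consider
$$f_\l(x,p)=\big(x+p,\ b\,(p+\nabla V(x+p))\big).$$
The map $f_0$ is generated by $H=\frac12|p-t\nabla V|^2-V$, and its action is $\frac12|y-x|^2+V(y)$. Assume that
\begin{equation}\label{crit}
\partial_{ii}V<-2\quad\text{on }\{x_i=1/2\},\qquad i=1,\dots,n.
\end{equation}
For the Froeschl\'e map, with
$$-4\pi^2V=k_1\cos2\pi x_1+k_2\cos2\pi x_2+k_3\cos2\pi(x_1+x_2),$$
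this holds when $k_1,k_2>2+|k_3|$.

As in \cite{Mat84}, the second variation gives $2+\partial_{ii}V\ge0$ along minimizing chains. So every $\cI(c,u)$ lies in an open cube, and all classes are of type (M). The Main Theorem therefore applies to every compact $Q$ and to every ball $K$ containing $0$.

Here one can also determine the size of the rotation set. There is $\kappa>0$ such that, for $b$ close to $1$, {\it every $\rho$ with $|\rho|\le\kappa/(1-b)$ is the rotation vector of a measure on an invariant Lipschitz graph in $\cB_\l$.} This order is optimal, since bounded orbits satisfy $|p|\le\|\nabla V\|_\infty/(1-b)$. Estimates of this size for $n=1$ are due to Crovisier \cite{Cro}.

To prove the statement, choose $\sigma>0$ and an interval $J$ around $1/2$ such that $\partial_{ii}V\le-2-3\sigma$ when $x_i\in J$. Take a smooth function $\phi$ supported in $J$ with integral $1$, and write $\sum c_i\phi(x_i)dx_i=\om_c+dg_c$, with $\om_c$ constant. Consider chains that minimize the discounted action with the drift $(1-b)(\om_c+dg_c)$. At their interior points the second variation gives
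$$1+b+b\,\partial_{ii}V+(1-b)c_i\phi'(x_i)\ge0.$$
If $b$ is close to $1$ and $(1-b)|c|\,\|\phi'\|_\infty\le\sigma$, this excludes $x_i\in J$. So the drift vanishes at all these points.

Starting from $v_0=u_\l$, the sequence
$$v_{k+1}=T_{\l,(1-b^k)c}\,v_k+(1-b)g_c$$
converges to the fixed point $u$ of $T_{\l,c}+(1-b)g_c$. The arcs of its minimizing chains start from points of $\cW_\l$. As at the end of the proof of Proposition \ref{prop:att}, the invariant graph defined by $u$ lies in $\cW_\l$. The semiconcavity constant of $u$, and hence its Lipschitz constant $C_0$, is bounded independently of $b$ and $c$. Since the displacement equals the momentum $c+du$, the set $\cR(c)$ of rotation vectors of this graph lies within $C_0$ of $c$. Kakutani's theorem for $c\mapsto\rho+c-\cR(c)$, on the ball $|c-\rho|\le C_0$, gives a class with $\rho\in\cR(c)$.
\end{example}

\begin{example}[{\bf Nearly integrable systems}]
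Let $n\ge2$, and write $\theta=(\theta^s,\theta^f)\in\T^{n-1}\times\T$ and $p=(p^s,p^f)$. Consider the resonant normal form
$$N_\e=H_*(p)+\e Z(\theta^s,p)+\e P(\theta,p,t),\qquad D^{-1}I\le\partial^2H_*\le DI,$$
with smooth $H_*$ and $Z$, and with $Z$ and the time-periodic term $P$ bounded in $C^r$, where $4\le r<\infty$. Let $\Upsilon$ be a compact arc of the resonance $\{\partial_{p^s}H_*=0\}$, whose endpoints are at distance $\ell>0$. Suppose that, for each $c\in\Upsilon$, the function $Z(\cdot,c)$ has a unique maximum, which is non-degenerate. Bernard, Kaloshin and Zhang \cite{BKZ} reduce a generic perturbation of $H_*$ to this form, along an arc whose length does not depend on $\e$.

We use their localization and genericity theorems in the following form. There is $\delta_0>0$ such that, for every small $\e>0$ and for a $C^r$-dense set of $P$ with $\|P\|_{C^2}<\delta_0$, each $c\in\Upsilon$ has these properties. Its Ma\~n\'e set projects into a small ball in the variable $\theta^s$, and one of two alternatives holds:
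\begin{itemize}
\item[1)] $\theta^f(\cI(c,u))\ne\T$ for every weak KAM solution $u$ of class $c$;
\item[2)] the Ma\~n\'e set is an invariant circle with irrational rotation number, and in a double cover of the torus $\T^{n-1}$ of the variable $\theta^s$, the Ma\~n\'e set minus the two lifts of this circle is totally disconnected.
\end{itemize}
The first alternative implies (M). In the second, the two lifts are the static classes of the cover, so (A) holds.

\begin{corollary}
Fix $c_0\in\Upsilon$ and a small $\e>0$, and add to $N_\e$ the friction $-\l(p-c_0)$. For a $C^r$-open and dense set of smooth $P$ with $\|P\|_{C^2}<\delta_0$, there is $\delta>0$ such that, for all small $\l>0$, the Birkhoff attractor has Hausdorff dimension at least $n+\delta$. It contains a compact invariant set with entropy at least $\delta$, whose rotation set has diameter at least $\ell/(3D)$.
\end{corollary}

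\begin{proof}
For $P$ in the dense set above, translate the momenta by $c_0$ and apply part (ii) with $K=\Upsilon-c_0$. It remains to estimate the diameter of $\partial\a(\Upsilon)$, which we do in the original variables. By monotonicity of $\a$ in the Hamiltonian, $|\a-H_*|=O(\e)$. Let $c',c''$ be the endpoints of $\Upsilon$, and let $\rho'\in\partial\a(c')$ and $\rho''\in\partial\a(c'')$. By convexity,
$$\langle c''-c',\rho''-\rho'\rangle\ge2\Big(\a(c')+\a(c'')-2\a\big(\tfrac{c'+c''}2\big)\Big)\ge\frac{\ell^2}{2D}-O(\e).$$
For small $\e$, this gives $|\rho''-\rho'|>\ell/(3D)$. By Remark \ref{rem:open}, the conclusions hold for $\cW_\l$ on an open set of $P$. For smooth $P$, part (iii) transfers them to $\cB_\l$.
\end{proof}

The bound $\ell/(3D)$ does not depend on $\e$. Nothing similar happens for a nearly integrable twist map followed by $p\mapsto bp$: invariant circles close to the zero section, on both sides of it, confine the Birkhoff attractor for every $b<1$.
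\end{example}

\begin{example}[{\bf The role of the hypotheses}]\label{ex:sharp}
Take the product of a map satisfying \eqref{crit} with the integrable map $(x,p)\mapsto(x+p,bp)$. The conservative limit has no invariant Lipschitz Lagrangian graph, since its minimizing orbits avoid a hypersurface. Yet, for $b<1$, every compactly supported invariant measure has zero rotation in the second factor. So the absence of invariant graphs does not imply (i).

For the pendulum, the classes in the interior of the flat piece of $\a$ are of type (M), and $\partial\a=\{0\}$ there. With friction, the maximal attractor consists of two equilibria and two connecting orbits \cite[Example 2]{MS}. It has dimension one and zero entropy. So the assumption on $\partial\a(K)$ in (ii,c) is needed.
\end{example}

\end{document}
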